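\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remk}[thm]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\db}{\bar\partial}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\h}{{\mathfrak h}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cS}{{\mathcal S}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Isospectrality without transplantation]{Isospectral translation surfaces without transplantation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct closed connected translation surfaces that have the same Laplace spectrum but whose eigenfunctions cannot be transplanted. Thus the converse of Sunada's theorem fails for translation surfaces. We also construct families of irreducible flat unitary bundles on punctured tori in which every eigenvalue has a prescribed large multiplicity, or a multiple of it.
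\end{abstract}

\maketitle

\section{Introduction}

Let $M$ and $M'$ be closed translation surfaces, each with the Friedrichs Laplacian of its flat cone metric. Say that a function on $M'$ is \emph{transplanted} from $M$ if, on some nonempty open set, it is a finite sum of terms $(Du)\circ\varphi$. Here $u$ is an eigenfunction of $M$, $D$ is a differential operator with constant coefficients, and $\varphi$ is a local isometry. If $M$ and $M'$ come from Sunada's construction, with or without fixed points, then every eigenfunction of $M'$ is transplanted from $M$, and no derivatives are needed.

\begin{thm}\label{Main}
There is a five-parameter family of pairs $M,M'$ of closed connected translation surfaces of genus seven such that
\begin{enumerate}
\item $M$ and $M'$ have the same Laplace spectrum, with multiplicities;
\item $M'$ has an isometric involution none of whose odd eigenfunctions is transplanted from $M$.
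\end{enumerate}
The family contains pairs of square-tiled surfaces.
\end{thm}

The surfaces are explicit: each consists of four copies of a square torus glued along four slits and a closed geodesic. Their spectra agree because of an outer automorphism of the Lie algebra $\mathfrak{so}_8$. We have not found plane domains with the same property.

Hillairet and Judge proved that almost every polygon has simple spectrum \cite{HJ1,HJ2}. One might expect more generally that, in a natural finite dimensional family, a multiplicity persists only if a symmetry forces it. Our second theorem contradicts this expectation. The terms are defined in \S\ref{Split}.

\begin{thm}\label{Mult}
Let $x_1,\dots,x_m$, $m\geq3$, be points of a flat torus $E$ such that the sums $x_i+x_j$, $i<j$, are distinct. Let $L$ be a flat line bundle on $E$ whose singular points are the $x_i$, with fluxes $a_i>0$ such that $a_1+\dots+a_m=1$. Then there is an irreducible flat bundle $W$ of rank $m-2$, singular exactly at the points $x_i+x_j$, $i<j$, such that
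\[ \dim\ker(\Delta_W-\lambda)~=~(m-2)\cdot\dim\ker(\Delta_L-\lambda)\qquad\text{for every }\lambda . \]
\end{thm}

The bundle $W$ is deformed with constant holonomy when the points and the torus move. For $m=6$ its holonomy can be finite, and we obtain families of translation surfaces whose multiplicities are larger than their covering group explains (Corollary \ref{Galois}).

Sunada's construction appears in \cite{Su}. Transplantation is due to Buser \cite{Bu} and B\'erard \cite{Be}, and it underlies the plane domains of Gordon, Webb and Wolpert \cite{GWW}. To our knowledge, every previously published pair of connected isospectral polygons or flat cone surfaces is transplantable; see the survey \cite{GT}. Pesce \cite{Pe} proved a converse to Sunada's theorem for generic metrics. Among all smooth metrics, the generic spectrum is simple \cite{Uh}, and among the metrics invariant under a finite group, the generic real eigenspaces are irreducible \cite{Ze,MS}.

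We use several known ideas. Analyticity is obtained as in \cite[\S2]{HJ1}. The local expansions and deformation equations of \S\ref{Split} adapt to the torus those of Sato, Miwa and Jimbo \cite{SMJ}. Variational formulas in terms of coefficients at cone points occur in \cite{HK}. The substitution (\ref{Regge}) is, up to sign, Regge's symmetry; see \cite{Bo} for its relation to the root system $D_4$. The bundle $W$ is an exterior square for the convolution of local systems \cite{Kz,KW}, and our choice of representations was suggested by Satake's list of symplectic embeddings \cite{Sa}.

\section{Analytic splitting of a singular point}\label{Split}

By a \emph{flat bundle} on a flat torus $E$ we mean a Hermitian vector bundle with a flat unitary connection over the complement of finitely many \emph{singular points}. Let $\Delta$ be the Friedrichs extension of $-4\partial\db$ from compactly supported smooth sections, and let $H^1$ be its form domain. The spectrum is discrete. Deleting finitely many further points changes neither $H^1$ nor $\Delta$.

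Near a singular point, with flat coordinate $z=re^{i\theta}$, the bundle is an orthogonal sum of line bundles. The sections of each are the functions satisfying $u(r,\theta+2\pi)=e^{2\pi ia}u(r,\theta)$ for some $a\in[0,1)$, called the \emph{flux}.

Fix $\lambda$ and put $c=-\lambda/4$. A \emph{solution} is a section that satisfies $\partial\db u=cu$ away from the singular points. For $\mu\notin\Z$ set
\[ \Phi_\mu(z)=\sum_{k\geq0}\frac{c^k\,z^{\mu+k}\,\bar z^{k}}{k!\,\Gamma(\mu+k+1)},\qquad \Psi_\mu(z)=\Phi_\mu(\bar z). \]
Then
\begin{equation}\label{Ladder}
\partial\Phi_\mu=\Phi_{\mu-1},\qquad \db\Phi_\mu=c\,\Phi_{\mu+1},\qquad
\db\Psi_\mu=\Psi_{\mu-1},\qquad \partial\Psi_\mu=c\,\Psi_{\mu+1}.
\end{equation}
In a summand with flux $a\neq0$, the Fourier series of a solution has the form
\begin{equation}\label{Expansion}
u~=\sum_{\mu\in a+\Z}\alpha_\mu\Phi_\mu~+\sum_{\mu\in-a+\Z}\beta_\mu\Psi_\mu .
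\end{equation}
We call $u$ \emph{regular} if it is bounded. Comparison with the solution of the Dirichlet problem on a small disc shows that this holds if and only if $u$ is locally in $H^1$, and if and only if only positive $\mu$ occur in (\ref{Expansion}). If $a=0$, a regular solution is smooth. The eigensections of $\Delta$ are the solutions that are regular at every singular point.

Let $u$ be an eigensection with eigenvalue $\lambda$. Suppose that $w$ differs from an element of the domain of $\Delta$ by $\alpha'\Phi_{a-1}+\beta'\Psi_{-a}$ times a cutoff function. Green's formula on the complement of a shrinking disc gives
\begin{equation}\label{Green}
\langle(\Delta-\lambda)w,u\rangle~=~-4\sin(\pi a)\,\big(\alpha'\,\overline{\beta_{1-a}}+\beta'\,\overline{\alpha_a}\big).
\end{equation}
If there are several such singular terms, their contributions add.

For the rest of this section, let $V$ be a flat bundle whose only singular point is $0$, with holonomy $-\mathrm{Id}$ about it. Assume that the disc $D=\{|z|<\frac12\}$ embeds in $E$. For $p\in D$, let $\cS_p$ be the line bundle on $D\setminus\{p\}$ with flux $\frac12$. Over $D$ we have $V=\cS_0\otimes F$ for a Hermitian vector space $F$.

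Let $y$ be a normal operator on $F$ with $\|y\|<\frac12$, and let $F_p$ be its eigenspace for the eigenvalue $p$. Define $V(y)$ by replacing $\cS_0\otimes F$ over $D$ with
\[ \bigoplus_p~\cS_p\otimes F_p . \]
Near $\partial D$, we identify $\cS_p$ with $\cS_0$ by moving the singular point along the segment from $0$ to $p$. We study the path $V(ty)$, $0\leq t\leq1$.

Call a solution on $V(ty)$ \emph{moderate} if each $F_p$-component is smooth on $D\setminus\{tp\}$ and only finitely many negative $\mu$ occur in its expansion at $tp$. Adding the coefficients of the various components gives vectors $\alpha_\mu,\beta_\mu\in F$. For $\lambda\neq0$ we form the formal series
\[ \alpha(u)=\sum_{n\in\Z}\alpha_{n-\frac12}\,\zeta^{-n}\in F((\zeta^{-1})),\qquad
\beta(u)=\sum_{n\in\Z}\beta_{n+\frac12}\,(\zeta/c)^{n}\in F((\zeta)). \]
By (\ref{Ladder}), $\partial$ multiplies both series by $\zeta$, and $\db$ multiplies both by $c/\zeta$. We write $\partial^{-1}$ for $\db/c$. A moderate solution is regular if and only if
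\begin{equation}\label{Regular}
\alpha(u)\in\zeta^{-1}F[[\zeta^{-1}]]\qquad\text{and}\qquad\beta(u)\in F[[\zeta]].
\end{equation}

Suppose that $\lambda$ is not an eigenvalue of $V(ty)$. For each $f\in F$ there is a unique moderate solution $\psi f$ whose only singular term is $\Phi_{-1/2}f$. It equals $w-(\Delta-\lambda)^{-1}[(\Delta-\lambda)w]$, where $w$ is the singular term times a cutoff function. We write $\alpha(\psi f)=Af$ and $\beta(\psi f)=Bf$, so that
\[ A=1+A_1\zeta^{-1}+A_2\zeta^{-2}+\cdots,\qquad B=B_0+B_1\zeta+\cdots \]
have coefficients in $\mathrm{End}(F)$. For fixed $t$, these coefficients are meromorphic in $\lambda$. A dot will denote the derivative in $t$.

\begin{lem}\label{Variation}
For $\lambda<0$, the coefficients of $A$ and $B$ are real-analytic in $t\in[0,1]$. The eigenvalues of $V(ty)$ form real-analytic branches $\lambda_j(t)$, and for each $t$ and $\lambda_*$,
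\begin{equation}\label{Residue}
\sum_{\lambda_j(t)=\lambda_*}\dot\lambda_j(t)~=~-2\re\,\Res_{\lambda=\lambda_*}\tr(yA_1).
\end{equation}
\end{lem}

\begin{proof}
Choose $\chi\in C_c^\infty(D)$ equal to $1$ near $\{|z|\leq\|y\|\}$. For $t$ near $t_0$, pull back the $F_p$-component by the diffeomorphism $z\mapsto z+(t-t_0)\,p\,\chi(z)$. This identifies the form domain of $V(ty)$ with that of $V(t_0y)$, also when $t_0=0$. The energy and the $L^2$ norm become forms whose coefficients are analytic in $t$, and independent of $t$ near the singular points. By \cite[Ch.~VII]{Ka}, the resolvent is analytic in $t$, and there are analytic branches $\lambda_j$ with analytic orthonormal eigensections $u_j$. The coefficients of $A$ and $B$ are Fourier coefficients on small circles, up to constants, so they are analytic too.

Let $\alpha^j,\beta^j\in F$ be the coefficients of $\Phi_{1/2}$ and $\Psi_{1/2}$ in $u_j$. Let $\dot u_j$ be the derivative at fixed $z$. Near $tp$, its $F_p$-component is the derivative of the pulled back section minus $(p\partial+\bar p\db)u_j$. Hence its singular part is $-\Phi_{-1/2}\,y\alpha^j-\Psi_{-1/2}\,y^*\beta^j$. Since $(\Delta-\lambda_j)\dot u_j=\dot\lambda_ju_j$, formula (\ref{Green}) gives
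\[ \dot\lambda_j~=~8\re\,\langle y\alpha^j,\beta^j\rangle . \]
The same formula gives $(\lambda-\lambda_j)\langle\psi f,u_j\rangle=-4\langle f,\beta^j\rangle$. So the residue of $A_1f$ at $\lambda_*$ is $-4\sum\langle f,\beta^j\rangle\alpha^j$, where the sum runs over $\lambda_j=\lambda_*$. Applying $y$ and taking the trace yields (\ref{Residue}).
\end{proof}

Now fix $\lambda<0$. The operator $B_0$ is invertible. Indeed, if $B_0f=0$, then $\db\psi f$ satisfies (\ref{Regular}) and so vanishes, whence $Af=0$ and $f=0$. We may therefore define
\[ h=y\zeta+c\,y^*\zeta^{-1},\qquad P=A^{-1}hA=\sum_{k\leq1}P_k\zeta^k,\qquad Q=B^{-1}hB=\sum_{k\geq-1}Q_k\zeta^k, \]
and $\Omega=P_1\zeta+P_0+Q_{-1}\zeta^{-1}$.

\begin{lem}\label{Lax}
We have
\[ \dot P=[\Omega,P],\qquad \dot Q=[\Omega,Q],\qquad \frac{d}{dt}\tr(yA_1)=\tr\big(P_1(P_{-1}-Q_{-1})\big). \]
\end{lem}

\begin{proof}
As in the last proof, the derivative $\dot\psi f$ at fixed $z$ is a moderate solution. Its series are $(\dot A-hA)f$ and $(\dot B-hB)f$. Thus the moderate solution
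\[ \dot\psi f+\partial\psi P_1f+\psi P_0f+\partial^{-1}\psi Q_{-1}f \]
has series $\big(\dot A-A(P-\Omega)\big)f$ and $\big(\dot B-B(Q-\Omega)\big)f$. Only negative powers of $\zeta$ occur in $\dot A$ and $P-\Omega$, and only nonnegative powers occur in $\dot B$ and $Q-\Omega$. So this solution is regular, and it vanishes. We obtain
\[ A^{-1}\dot A=P-\Omega,\qquad B^{-1}\dot B=Q-\Omega . \]
The first two equations follow, since $\dot P=[P,A^{-1}\dot A]$ and $\dot Q=[Q,B^{-1}\dot B]$. The third follows from $\dot A_1=P_{-1}-Q_{-1}$ and $P_1=y$.
\end{proof}

These equations involve only brackets and the trace form. They do not otherwise depend on how the matrices act on $F$, and this is the source of isospectrality.

\begin{prop}\label{Principle}
Let $\g\subset\mathrm{End}(F)$ be a complex Lie subalgebra. Let $\tau$ be an automorphism of $\g$ that preserves the form $\tr(xx')$ and fixes a subalgebra $\h$ pointwise. Suppose that, for every $\lambda<0$, the series $A$ and $B$ of the unsplit bundle $V$ have the following properties:
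\begin{enumerate}
\item the coefficients of $\log A$ and $\log(B_0^{-1}B)$ lie in $\h$;
\item $B_0$ is a scalar times an element of the group generated by $\exp\h$.
\end{enumerate}
Let $y,y'$ be normal operators of norm less than $\frac12$ such that $y,y^*\in\g$, $\tau y=y'$ and $\tau(y^*)=y'^*$. Then $V(y)$ and $V(y')$ are isospectral.
\end{prop}

\begin{proof}
Mark the objects attached to $V(ty')$ with a prime, and let $\lambda<0$. At $t=0$ we have $A'=A$ and $B'=B$. By hypothesis, conjugation by either series preserves the $\g$-valued series and commutes with $\tau$. Since $h'=\tau h$, we get $P'=\tau P$ and $Q'=\tau Q$ at $t=0$. Since $A_1\in\h$, we also have $\tr(y'A_1')=\tr(yA_1)$ at $t=0$.

By Lemma \ref{Lax}, each $t$-derivative of $\tr(yA_1)$ of positive order is a universal finite sum of terms $\tr(xx')$, where $x$ and $x'$ are iterated brackets of coefficients of $P$ and $Q$. Hence $\tr(yA_1)$ and $\tr(y'A_1')$ have the same Taylor series at $t=0$. By analyticity they agree for all $t\in[0,1]$, first for $\lambda<0$ and then for all $\lambda$.

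Let $\phi\in C_c^\infty(\R)$. The pull-back used in Lemma \ref{Variation} gives $|\dot\lambda_j|\leq C\lambda_j$, so only finitely many branches meet the support of $\phi$. By (\ref{Residue}), the function
\[ t~\longmapsto~\sum_j\phi(\lambda_j(t))-\sum_j\phi(\lambda'_j(t)) \]
has zero derivative. It vanishes at $t=0$, and therefore at $t=1$.
\end{proof}

\section{Proof of Theorem \ref{Main}}

We begin with the surfaces. Let $e_1,e_2$ be the standard basis of $\R^2$, let $\rho$ be the rotation by $\pi/4$, and put $J=\rho^2$. For $n\in\{0,1\}$, let $r_n^+$ and $r_n^-$ be the orthogonal reflections that reverse $\rho^ne_1$ and $\rho^ne_2$ respectively. These reflections and $J$ permute the four vectors $\pm e_1,\pm e_2$.

Let $\eta=(\eta_{mn})_{m,n\in\{0,1\}}$ be four complex numbers of modulus less than $\frac12$. Take four copies of the cylinder $\{-\frac12\leq\im z\leq\frac32\}/2\Z$, labelled by $e\in\{\pm e_1,\pm e_2\}$. Cut each along the four segments
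\[ s_n^\pm~=~[\,in\pm\eta_{0n},~1+in\pm\eta_{1n}\,],\qquad n\in\{0,1\}. \]
Reglue so that a path crossing $s_n^\pm$ passes from sheet $e$ to sheet $r_n^\pm e$. The segments $s_n^+$ and $s_n^-$ may meet, which is harmless because $r_n^+$ and $r_n^-$ commute. Finally, for $\im z=-\frac12$, glue $(z,e)$ to $(z+2i,Je)$.

The result is a connected translation surface $M_\eta$, a four-sheeted branched cover of $\C/(2\Z+2i\Z)$. Suppose that no $\eta_{mn}$ vanishes. Then there is one cone point of angle $4\pi$ above each endpoint of $s_0^\pm$, and there are two above each endpoint of $s_1^\pm$. This makes twelve in all, so the genus is seven.

The map $e\mapsto-e$ is an isometric involution of $M_\eta$. Let $N_\eta$ be the quotient. The odd functions on $M_\eta$ are the functions $(z,e)\mapsto u(z)\cdot e$, where $u$ is a section of a flat bundle $V_\eta$ of rank two. Hence
\begin{equation}\label{Sum}
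\mathrm{spec}(M_\eta)~=~\mathrm{spec}(N_\eta)\sqcup\mathrm{spec}(V_\eta).
\end{equation}
Define
\begin{equation}\label{Regge}
\eta'_{mn}~=~\eta_{mn}-\tfrac12(\eta_{00}+\eta_{10}+\eta_{01}+\eta_{11}).
\end{equation}
Theorem \ref{Main} will be deduced from the next statement.

\begin{thm}\label{Odd}
If all $\eta_{mn}$ and $\eta'_{mn}$ have modulus less than $\frac12$, then $V_\eta$ and $V_{\eta'}$ are isospectral.
\end{thm}

\begin{proof}
We verify the hypotheses of Proposition \ref{Principle} in three steps.

\smallskip\noindent
\emph{Step 1: reduction to one singular point.}
Let $\cS$ be the flat line bundle on $\C\setminus(\Z+i\Z)$ whose sections are functions that change sign across the segments $[2k,2k+1]+in$, $k,n\in\Z$. Put $\sigma(z)=(-1)^{\lfloor\im z\rfloor}$. The formulas
\[ T_1u(z)=\sigma(z)u(z+1),\qquad T_2u(z)=u(z+i),\qquad Ru(z)=\sigma(z)u(-z) \]
lift two translations and a half-turn to $\cS$. One checks directly that
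\begin{equation}\label{Anti}
T_1T_2=-T_2T_1,\qquad T_jR=-RT_j^{-1}.
\end{equation}
When $\eta=0$, the sections of $V_\eta$ are the sections $u$ of $\cS\otimes\C^2$ with $T_1^2u=u$ and $T_2^2u=Ju$. To such a section we associate
\[ U=(U_{mn})_{m,n\in\{0,1\}},\qquad U_{mn}=\rho^{-n}\,T_1^mT_2^nu . \]
It takes values in $F=\C^2\otimes\C^2\otimes\C^2$, where the first factor is indexed by $m$ and the second by $n$. Let
\[ X=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad Y=\begin{pmatrix}0&-i\\i&0\end{pmatrix},\qquad Z=\begin{pmatrix}1&0\\0&-1\end{pmatrix}, \]
and let $I$ be the identity. A word of three letters will denote a tensor product, so that $ZXI=Z\otimes X\otimes I$. By (\ref{Anti}) we have $T_jU=g_jU$, where
\[ g_1=XII,\qquad g_2=Z\otimes X\otimes\rho=\tfrac1{\sqrt2}\,(ZXI-i\,ZXY). \]
The unitary operators $g_1,g_2$ anticommute. So the conditions $T_jU=g_jU$ define a flat bundle $V$ on $\C/(\Z+i\Z)$ of the kind considered in \S\ref{Split}. The map $u\mapsto U$ is unitary, with inverse $U\mapsto U_{00}$, and it intertwines the Laplacians.

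For general $\eta$, the singular point $m+in$ of the component of $u$ along $\rho^ne_1$ is moved by $\eta_{mn}$. That of the component along $\rho^ne_2$ is moved by $-\eta_{mn}$. These are the two components of $U_{mn}$ near $0$. Thus the same map identifies the Laplacian of $V_\eta$ with that of $V(y)$, where
\[ y~=~\mathrm{diag}(\eta_{mn})\otimes Z~=~y_0\,IIZ+y_1\,ZIZ+y_2\,IZZ+y_3\,ZZZ \]
for suitable $y_k\in\C$, and $y_0=\frac14\sum\eta_{mn}$. The substitution (\ref{Regge}) changes the sign of $y_0$ and preserves $y_1,y_2,y_3$.

\smallskip\noindent
\emph{Step 2: the Lie algebra.}
The seven matrices
\[ \gamma_1,\dots,\gamma_7~=~XIX,\quad ZXX,\quad YXX,\quad XZY,\quad IXY,\quad XYY,\quad IIZ \]
anticommute pairwise and have square $1$. Let $\g_1$ be their span, and let $\g_2$ be the span of the products $\gamma_j\gamma_k$, $j<k$. Then
\[ [\g_1,\g_1]\subset\g_2,\qquad[\g_2,\g_1]\subset\g_1,\qquad[\g_2,\g_2]\subset\g_2 . \]
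A product of three of the $\gamma_j$ anticommutes with any $\gamma_k$ that does not occur in it, and so is traceless. Hence $\g_1$ and $\g_2$ are orthogonal for the trace form. This form is nondegenerate on $\g_1$, so $\g_1\cap\g_2=0$. It follows that $\g=\g_1\oplus\g_2$ is a Lie algebra, and that the map $\tau$ equal to $-1$ on $\g_1$ and $+1$ on $\g_2$ is an automorphism preserving the trace form.

The matrices $ZIZ$, $IZZ$, $ZZZ$ are multiples of $\gamma_2\gamma_5$, $\gamma_1\gamma_4$, $\gamma_3\gamma_6$, while $IIZ=\gamma_7$. So $y,y^*\in\g$. If $y'$ corresponds to $\eta'$, then $\tau y=y'$ and $\tau(y^*)=y'^*$.

Let $\h\subset\g_2$ be spanned by the products of two distinct elements of $\{\gamma_1,\gamma_2,\gamma_3,\gamma_7\}$, that is, by
\[ XII,\quad ZXI,\quad YXI,\quad XIY,\quad ZXY,\quad YXY . \]
Let $\cA$ be the span of $\h$, $III$ and $IIY$. This is a $*$-algebra. The eigenspaces of its central element $IIY$ split it as $M_2(\C)\oplus M_2(\C)$, and then $\h=\mathfrak{sl}_2\oplus\mathfrak{sl}_2$. Note that $g_1,g_2\in\h$.

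Let $q(f,f')=f^{T}(YIX)f'$, and let $x^\dagger$ denote the adjoint of $x$ for this bilinear form. The map $\dagger$ fixes $IIY$ and negates $XII$, $ZXI$ and $YXI$. Hence $\h=\{x\in\cA~|~x^\dagger=-x\}$, and $\dagger$ is the adjugate on each factor of $\cA$. In particular
\begin{equation}\label{SL}
\{x\in\cA~|~x^\dagger x=1\}~=~\mathrm{SL}_2(\C)\times\mathrm{SL}_2(\C),
\end{equation}
and this group is generated by $\exp\h$.

\smallskip\noindent
\emph{Step 3: the series of the unsplit bundle.}
Fix $\lambda<0$. An endomorphism of $F$ that commutes with $\cA$ commutes with $g_1$ and $g_2$, and so acts on the solutions on $V$. By the uniqueness of $\psi$, it commutes with $A$ and $B$. The double commutant theorem shows that $A$ and $B$ have coefficients in $\cA$. We claim that
\begin{equation}\label{Wronskian}
A^\dagger A~=~c^{-1}B^\dagger B~=~1.
\end{equation}

Let $U,U'$ be moderate solutions on $V$. The scalar one-form
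\[ q(\partial U,RU')\,dz+q(U,\db RU')\,d\bar z \]
is closed, since $U$ and $RU'$ are both solutions. It is invariant under $\Z+i\Z$, by (\ref{Anti}) and $g_j^\dagger=-g_j$. So its integral over a small circle about $0$ vanishes.

Near $0$, the operator $R$ is the shift $\theta\mapsto\theta+\pi$, up to a sign that we may ignore. Thus $R\Phi_\mu=e^{i\pi\mu}\Phi_\mu$ and $R\Psi_\mu=e^{-i\pi\mu}\Psi_\mu$. For scalar solutions put $\{u,w\}=\oint\partial u\,w\,dz+u\,\db w\,d\bar z$. This does not depend on the radius, and it vanishes unless $u$ and $w$ have opposite angular frequencies. Letting the radius tend to zero gives
\[ \{\Phi_\mu,\Phi_{-\mu}\}=\{\Psi_\mu,\Psi_{-\mu}\}=2i\sin\pi\mu . \]
Since $c$ is real, $\Psi_\mu=\overline{\Phi_\mu}$. So $\{\Phi_\mu,\Psi_\mu\}=2\re\oint\overline{\Phi_\mu}\,\Phi_{\mu-1}\,dz$, which vanishes because the integrand is imaginary. Likewise $\{\Psi_\mu,\Phi_\mu\}=0$. For $\mu\in\frac12+\Z$ we have $2ie^{\mp i\pi\mu}\sin\pi\mu=\pm2$. Therefore
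\[ \sum_\mu q(\alpha_\mu,\alpha'_{-\mu})~=~\sum_\mu q(\beta_\mu,\beta'_{-\mu}). \]
This says that $q(\alpha(U),\alpha(U'))$ and $c^{-1}q(\beta(U),\beta(U'))$ have the same coefficient of $\zeta^{-1}$. Taking $U=\partial^k\psi f$ for all $k\in\Z$, and $U'=\psi f'$, we find $A^\dagger A=c^{-1}B^\dagger B$. The left side is $1$ plus negative powers of $\zeta$, and the right side has no negative powers. This proves (\ref{Wronskian}).

It follows that $\dagger$ negates $\log A$ and $\log(B_0^{-1}B)$, so their coefficients lie in $\h$. Also $B_0/\sqrt c$ lies in the group (\ref{SL}). Proposition \ref{Principle} now applies.
\end{proof}

\begin{remk}
The algebra $\g$ is $\mathfrak{so}_8$, and $F$ is a half-spin representation. Composing with $\tau$ gives the other half-spin representation. This is why $y$ and $\tau y$ can have different eigenvalues.
\end{remk}

We now choose $\eta$ so that the even spectra agree as well. Suppose that, for some real number $b$,
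\begin{equation}\label{Family}
\eta_{00}+\eta_{10}+\eta_{01}+\eta_{11}=4ib,\qquad \im\eta_{01}=\im\eta_{11}=b .
\end{equation}
These conditions define a real subspace of $\C^4$ of dimension five, on which $\eta'_{m1}=\overline{\eta_{m1}}$. The surface $N_\eta$ is the double cover of the torus whose sheets are exchanged across $s_1^+$, $s_1^-$ and the circle $\im z=\frac32$. Reflection in the line $\im z=1$ takes these slits to the slits of $N_{\eta'}$, and takes the circle to $\im z=\frac12$. Relabelling the sheets over the band $|\im z|<\frac12$ moves the circle back. Thus $N_\eta$ and $N_{\eta'}$ are isometric. By (\ref{Sum}) and Theorem \ref{Odd}, the surfaces $M=M_\eta$ and $M'=M_{\eta'}$ are isospectral.

For $0<\varepsilon<\frac18$, condition (\ref{Family}) and the hypothesis of Theorem \ref{Odd} hold for
\begin{equation}\label{Example}
\begin{aligned}
(\eta_{00},\eta_{10},\eta_{01},\eta_{11})&=\varepsilon\,(3i,\,-2-i,\,1+i,\,1+i),\\
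(\eta'_{00},\eta'_{10},\eta'_{01},\eta'_{11})&=\varepsilon\,(i,\,-2-3i,\,1-i,\,1-i).
\end{aligned}
\end{equation}
If $\varepsilon$ is rational, both surfaces are square-tiled. Pull $V_\eta$ and $V_{\eta'}$ back to $\C$, and let $S$ and $S'$ be the sets of points about which they have nontrivial holonomy. Thus $S$ consists of the points $m+in\pm\eta_{mn}$ modulo $2\Z+2i\Z$. Two points of $S$ are at distance at least $\min(2\sqrt2\,\varepsilon,1-6\varepsilon)>2\varepsilon$, whereas $S'$ contains two points at distance $2\varepsilon$. So $S$ and $S'$ are not congruent. The same is true for all $\eta$ that satisfy (\ref{Family}) and are close to (\ref{Example}). These $\eta$ form our family.

It remains to prove assertion (2). Suppose that an odd eigenfunction $f$ of $M'$ equals $\sum_j(D_ju_j)\circ\varphi_j$ on an open set. In the coordinate $z$, each $\varphi_j$ extends to an isometry of $\C$. Both sides continue analytically along all paths in the complement of the discrete set $S'\cup\bigcup_j\varphi_j^{-1}(S)$. Let $\Pi$ be the fundamental group of this complement.

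The holonomy of $V_{\eta'}$ on $\Pi$ contains reflections in two lines at angle $\pi/4$, so it is irreducible. It is real, and hence self-dual. The continuations of the germ of $f$ therefore span a $\Pi$-module isomorphic to $V_{\eta'}$. The continuations of $(D_ju_j)\circ\varphi_j$ span a quotient of the permutation module of the four sheets of $M$, pulled back by $\varphi_j$. That module is the sum of $\varphi_j^*V_\eta$ and two modules of dimension one. Comparing composition factors, we get $V_{\eta'}\cong\varphi_j^*V_\eta$ for some $j$. Then $S'=\varphi_j^{-1}(S)$, which is a contradiction. \qed

\section{Proof of Theorem \ref{Mult}}

We construct $W$ as a bundle of cohomology groups, and its eigensections as periods of closed one-forms. For $x\in E$, let $\pi:E\to\Sigma_x$ be the quotient by the involution $z\mapsto x-z$. Then $\Sigma_x$ is a sphere, namely the fibre over $x$ of the sum map $\mathrm{Sym}^2E\to E$. The bundle $L(z)\otimes L(z')$ descends to a flat line bundle $\mathcal L$ on $\mathrm{Sym}^2(E\setminus\{x_1,\dots,x_m\})$. If $x$ is not one of the sums $x_i+x_j$, $i<j$, then the points $p_i=\pi(x_i)$ are distinct, and the restriction of $\mathcal L$ to $\Sigma_x^\circ=\Sigma_x\setminus\{p_1,\dots,p_m\}$ has flux $a_i$ at $p_i$. Set
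\[ W_x~=~H^1(\Sigma_x^\circ,\mathcal L)~=~H_1(\Sigma_x^\circ,\mathcal L^*)^* . \]

We use the following facts from \cite[\S2]{DM}. The space $W_x$ has dimension $m-2$. An arc between two punctures defines a homology class, represented by a compact cycle in which the ends of the arc are replaced by multiples of small circles. The Hermitian intersection form has signature $\big(\sum a_i-1,\ \sum(1-a_i)-1\big)$, up to order. Since $\sum a_i=1$, this form is definite. Hence the spaces $W_x$, with their Gauss--Manin connection, form a flat unitary bundle $W$.

Let $x=x_i+x_j+s$ with $s$ small. Then $z$ is a coordinate on $\Sigma_x$ near $x_i$, in which $p_i=x_i$ and $p_j=x_i+s$. A circle surrounding these two points has nontrivial holonomy, because $0<a_i+a_j<1$. By the Mayer--Vietoris sequence, $H_1$ is the direct sum of the line spanned by the segment $\delta_{ij}=[x_i,x_i+s]$ and the homology of the exterior of the circle. When $s$ turns once about $0$, both ends of $\delta_{ij}$ turn once, and the exterior cycles are unchanged. So near $x_i+x_j$, the bundle $W$ is the sum of a line bundle of flux $a_i+a_j$, whose coordinate is the period over $\delta_{ij}$, and a trivial bundle.

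Fix an eigenvalue $\lambda$ of $L$. It is positive, since $L$ has no parallel section. Given solutions $u,w$ on $L$, the one-form
\[ \omega_x(u,w)~=~u(z)\,(\partial w)(x-z)\,dz-(\db u)(z)\,w(x-z)\,d\bar z \]
is closed. Define a section $u\wedge w$ of $W$ by
\[ (u\wedge w)(x):~\gamma~\longmapsto~\int_{\pi^{-1}\gamma}\omega_x(u,w). \]
Locally in $x$, the cycle $\pi^{-1}\gamma$ may be held fixed in $E$. Differentiating under the integral shows that $u\wedge w$ is a solution and that $\db(u\wedge w)=u\wedge\db w$. The Lie derivative of $\omega_x(u,w)$ along $\partial/\partial\bar z$ is exact, and it equals $\omega_x(\db u,w)-\omega_x(u,\db w)$. Hence
\begin{equation}\label{Commute}
\db(u\wedge w)~=~(\db u)\wedge w .
\end{equation}

Let $\cN$ be the space of solutions on $L$ whose only singular term at each $x_k$ is a multiple $b_k\Psi_{-a_k}$. This defines a map $b:\cN\to\C^m$. Its kernel is the eigenspace $\cE=\ker(\Delta_L-\lambda)$, and $\db\cE\subset\cN$ by (\ref{Ladder}).

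\begin{lem}\label{Wedge}
If $u\in\cE$ and $w\in\cN$, then $u\wedge w$ is regular. Its coefficient of $\Psi_{1-a_i-a_j}$ at $x_i+x_j$ is $b_j(\db u)\,b_i(w)-b_i(\db u)\,b_j(w)$.
\end{lem}

\begin{proof}
The periods over exterior cycles are smooth at $s=0$. In a coordinate centered at $x_k$ we have, for some constants $C_k,C_k'$,
\begin{align*}
u&=C_kz^{a_k}+O(r^{1-a_k}),& \partial w&=C_k'z^{a_k-1}+O(1),\\
\db u&=\frac{b_k(\db u)\,\bar z^{-a_k}}{\Gamma(1-a_k)}+O(1),& w&=\frac{b_k(w)\,\bar z^{-a_k}}{\Gamma(1-a_k)}+O(1).
\end{align*}
All exponents exceed $-1$, so the period over $\delta_{ij}$ is a convergent integral. The preimage of $\delta_{ij}$ consists of the segment from $x_i$ to $x_i+s$ and the segment from $x_j+s$ to $x_j$. Euler's beta integral shows that the first contributes
\[ C\,s^{a_i+a_j}-b_i(\db u)\,b_j(w)\,\frac{\bar s^{\,1-a_i-a_j}}{\Gamma(2-a_i-a_j)}+o\big(|s|^{1-a_i-a_j}\big). \]
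The second contributes the negative of a similar expression, with $i$ and $j$ exchanged. So the period is bounded. The two displayed powers of $s$ have different angular frequencies, and the formula follows.
\end{proof}

The hypothesis $\sum a_i=1$ also restricts the structure of $\cE$.

\begin{lem}\label{String}
Let $d=\dim\cE$. There is $g\in\cE$ such that $g,\db g,\dots,\db^{d-1}g$ is a basis of $\cE$ and $\db^{d}g\notin\cE$.
\end{lem}

\begin{proof}
Put $\kappa=\sqrt\lambda/2$, $D=\partial+\kappa$ and $\bar D=\db-\kappa$. These are the two halves of a flat unitary connection on $L$ with the same fluxes. For $v\in H^1$, the quantity $4\|\bar Dv\|^2$ is the energy of $v$ for that connection. So $\bar D:H^1\to L^2$ has closed range.

A nonzero section orthogonal to the range is killed by $D$. In a parallel unit frame for the new connection it is antiholomorphic. Being in $L^2$, it has order $-a_k+n_k$ at $x_k$ for an integer $n_k\geq0$. The logarithm of its norm is harmonic away from its zeros and the $x_k$, so its orders add up to zero. Thus it has exactly one zero, if we count $n_k$ zeros at $x_k$. The ratio of two such sections is the conjugate of an elliptic function with at most one pole, and is therefore constant. So the range of $\bar D$ has codimension at most one.

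Suppose that $u=\bar Dv\in\cE$ with $v\in H^1$. Put
\[ f~=~(\partial\db+\kappa^2)v~=~D(u+\kappa v)-\kappa u~\in~L^2 . \]
Then $v$ lies in the domain of $\Delta$ and $f=-\frac14(\Delta-\lambda)v$, so $f$ is orthogonal to $u$. Also $\bar Df=(\partial\db+\kappa^2)u=0$, so $f$ is orthogonal to $D(H^1)$. Hence $f=0$. Thus $v\in\cE$, and $\db v=u+\kappa v\in\cE$.

It follows that $\{v\in\cE~|~\db v\in\cE\}$ has codimension at most one in $\cE$. By induction, $\{v\in\cE~|~\db v,\dots,\db^jv\in\cE\}$ has codimension at most $j$. Take a nonzero $g$ in this space for $j=d-1$. If $g,\db g,\dots,\db^dg$ were dependent, some nonzero solution would be an eigenvector of $\db$, and hence of $\partial$. It would locally be an exponential, which is impossible when the flux is nonzero.
\end{proof}

We now count eigensections of $W$. By the Fredholm alternative and (\ref{Green}), a vector $(b_k)$ lies in $b(\cN)$ if and only if
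\[ \sum_k\sin(\pi a_k)\,b_k\,\overline{\alpha^k(u)}=0\qquad\text{for all }u\in\cE, \]
where $\alpha^k(u)$ is the coefficient of $\Phi_{a_k}$ at $x_k$. By (\ref{Ladder}), these coefficients vanish for $u=\db^ng$, $1\leq n<d$. So $\dim b(\cN)\geq m-1$. The vector $b^0=b(\db^dg)$ is nonzero. Choose a subspace $\cN_0\subset\cN$ of dimension $m-2$ that $b$ maps injectively into $\C^m/\C b^0$.

Let $w_0,\dots,w_n\in\cN_0$, with $n<d$ and $w_n\neq0$. By Lemma \ref{Wedge}, the section
\begin{equation}\label{Sections}
v~=~g\wedge w_0+(\db g)\wedge w_1+\dots+(\db^ng)\wedge w_n
\end{equation}
lies in $\ker(\Delta_W-\lambda)$. Apply $\db^{\,d-1-n}$ and use (\ref{Commute}). Since $b(\db^kg)=0$ for $k<d$, the coefficient of $\Psi_{1-a_i-a_j}$ in $\db^{\,d-1-n}v$ is
\begin{equation}\label{Minors}
b^0_j\,b_i(w_n)-b^0_i\,b_j(w_n).
\end{equation}
These numbers are not all zero, so $v\neq0$. This proves that
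\begin{equation}\label{Inequality}
\dim\ker(\Delta_W-\lambda)~\geq~(m-2)\dim\ker(\Delta_L-\lambda).
\end{equation}

To obtain equality we compare heat traces. In the plane with one singular point of flux $a$, the heat kernel on the diagonal is given by the classical formula
\[ \frac1{4\pi t}\left(1-\frac{\sin\pi a}{\pi}\int_\R e^{-r^2(1+\cosh s)/2t}\,\frac{e^{as}}{1+e^s}\,ds\right). \]
The integral of the correction term over the plane is $-\frac12a(1-a)$; see \cite{ASWZ}. By locality of the heat kernel, a flat bundle of rank $N$ on $E$ satisfies
\[ \tr e^{-t\Delta}~=~\frac{N\cdot\mathrm{area}(E)}{4\pi t}-\frac12\sum a(1-a)+o(1)\qquad(t\to0), \]
where the sum runs over all of its fluxes. Since $\sum a_i=1$,
\[ \sum_{i<j}(a_i+a_j)(1-a_i-a_j)~=~(m-2)\Big(1-\sum_ia_i^2\Big)~=~(m-2)\sum_ia_i(1-a_i). \]
Hence $\tr e^{-t\Delta_W}-(m-2)\tr e^{-t\Delta_L}$ tends to $0$ with $t$. By (\ref{Inequality}), this difference is a sum of exponentials $e^{-\lambda t}$ with nonnegative coefficients, so it vanishes identically. Thus equality holds in (\ref{Inequality}) for every real $\lambda$, and every eigensection of $W$ has the form (\ref{Sections}).

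It remains to show that $W$ is irreducible. Suppose that $W=W_1\oplus W_2$ is a flat orthogonal decomposition. At each point $x_i+x_j$, the line of nonzero flux lies in one of the summands. The configurations with distinct sums form a connected set. As the configuration moves, the decomposition and this assignment of lines persist.

Given distinct $i,j,k$, move $x_j$ close to $x_k$, and take a generic $x$ near $x_i+x_j$. The segments $\delta_{ij}$ and $\delta_{ik}$ then lie in a small disc and meet only at their common endpoint. Their intersection number is nonzero, because the small circle replacing that end of one segment crosses the other segment once. So the pairs $\{i,j\}$ and $\{i,k\}$ are assigned to the same summand. It follows that all pairs are assigned to one summand, say $W_1$.

If $W_2\neq0$, it has an eigensection $v$. All derivatives of $v$ are sections of $W_2$, so all the numbers (\ref{Minors}) vanish. This contradiction completes the proof. \qed

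\begin{coro}\label{Galois}
There is a finite group $G$, with an irreducible complex representation $\varrho$ of dimension four, that has the following property. For every flat torus and any six points $x_i$ with distinct sums $x_i+x_j$, $i<j$, there is a connected translation surface that is a $G$-cover of the torus branched over these fifteen sums, and in each of whose eigenspaces the multiplicity of $\varrho$ is divisible by four.
\end{coro}

\begin{proof}
Take $m=6$ and $a_i=\frac16$, and let the holonomy of $L$ take values in the sixth roots of unity. The holonomy group $G$ of $W$ is unitary and preserves the lattice of cohomology classes with coefficients in $\Z[e^{i\pi/3}]$. So $G$ is finite. It is unchanged when the torus and the points move. On the associated $G$-cover, the multiplicity of $\varrho=W_x^*$ in the $\lambda$-eigenspace equals $\dim\ker(\Delta_W-\lambda)$. Now apply Theorem \ref{Mult}.
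\end{proof}

By Weyl's law, $\varrho$ accounts for a positive proportion of the spectrum of these surfaces. In contrast, a real eigenspace that is irreducible under $G$ contains $\varrho$ at most twice after complexification.

\begin{thebibliography}{ASWZ}

\bibitem[ASWZ]{ASWZ} D. Arovas, R. Schrieffer, F. Wilczek and A. Zee, \emph{Statistical mechanics of anyons}, Nuclear Phys. B 251 (1985).

\bibitem[Be]{Be} P. B\'erard, \emph{Transplantation et isospectralit\'e I}, Math. Ann. 292 (1992).

\bibitem[Bo]{Bo} P. Boalch, \emph{Regge and Okamoto symmetries}, Comm. Math. Phys. 276 (2007).

\bibitem[Bu]{Bu} P. Buser, \emph{Isospectral Riemann surfaces}, Ann. Inst. Fourier 36 (1986).

\bibitem[DM]{DM} P. Deligne and G. D. Mostow, \emph{Monodromy of hypergeometric functions and non-lattice integral monodromy}, Publ. Math. IH\'ES 63 (1986).

\bibitem[GT]{GT} O. Giraud and K. Thas, \emph{Hearing shapes of drums: mathematical and physical aspects of isospectrality}, Rev. Mod. Phys. 82 (2010); arXiv:1101.1239.

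\bibitem[GWW]{GWW} C. Gordon, D. Webb and S. Wolpert, \emph{Isospectral plane domains and surfaces via Riemannian orbifolds}, Invent. Math. 110 (1992).

\bibitem[HJ1]{HJ1} L. Hillairet and C. Judge, \emph{Generic spectral simplicity of polygons}, Proc. Amer. Math. Soc. 137 (2009), 2139--2145.

\bibitem[HJ2]{HJ2} L. Hillairet and C. Judge, \emph{Spectral simplicity and asymptotic separation of variables}, Comm. Math. Phys. 302 (2011).

\bibitem[HK]{HK} L. Hillairet and A. Kokotov, \emph{Krein formula and $S$-matrix for Euclidean surfaces with conical singularities}, J. Geom. Anal. 23 (2013).

\bibitem[Ka]{Ka} T. Kato, \emph{Perturbation theory for linear operators}, Springer, 1995.

\bibitem[Kz]{Kz} N. Katz, \emph{Rigid local systems}, Ann. of Math. Studies 139, Princeton, 1996.

\bibitem[KW]{KW} T. Kr\"amer and R. Weissauer, \emph{Vanishing theorems for constructible sheaves on abelian varieties}, J. Algebraic Geom. 24 (2015).

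\bibitem[MS]{MS} E. Morozov and E. Shelukhin, \emph{Generic equivariant simplicity of the spectrum of Laplace-type operators with finite symmetry}, arXiv:2611.15832.

\bibitem[Pe]{Pe} H. Pesce, \emph{Une r\'eciproque g\'en\'erique du th\'eor\`eme de Sunada}, Compositio Math. 109 (1997).

\bibitem[Sa]{Sa} I. Satake, \emph{Holomorphic imbeddings of symmetric domains into a Siegel space}, Amer. J. Math. 87 (1965).

\bibitem[SMJ]{SMJ} M. Sato, T. Miwa and M. Jimbo, \emph{Holonomic quantum fields III}, Publ. RIMS 15 (1979).

\bibitem[Su]{Su} T. Sunada, \emph{Riemannian coverings and isospectral manifolds}, Ann. of Math. 121 (1985).

\bibitem[Uh]{Uh} K. Uhlenbeck, \emph{Generic properties of eigenfunctions}, Amer. J. Math. 98 (1976).

\bibitem[Ze]{Ze} S. Zelditch, \emph{On the generic spectrum of a Riemannian cover}, Ann. Inst. Fourier 40 (1990), 407--442.

\end{thebibliography}

\end{document}
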